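# Geometric Langlands duality for Godement–Jacquet and theta periods

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the global period conjecture of Ben-Zvi–Sakellaridis–Venkatesh for spaces of matrices of every size, and for the generalized Whittaker periods of hook type on $\mathrm{GL}_n$. We work in the de Rham setting and up to an overall cohomological shift. The isomorphisms hold over the whole stack of local systems, so they account for the poles of $L$-functions and for non-tempered Arthur parameters.

## 1. Introduction

Several basic constructions in the theory of automorphic forms come from summing a Schwartz function over the rational points of a space of matrices:

- $1\times1$ matrices give the theta function of Tate's thesis.
- $n\times n$ matrices give the kernel of the Godement–Jacquet integral [GJ], which represents the standard $L$-function of $\mathrm{GL}_n$.
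- Rectangular matrices give the theta correspondence for $(\mathrm{GL}_m,\mathrm{GL}_n)$, which includes the mirabolic Eisenstein series and produces non-tempered forms.

Each of these sums has a sheaf-theoretic counterpart on a moduli stack of bundles. Feng and Wang [FW] computed the Langlands transform of the first. We compute the transforms of the other two, in all ranks.

### 1.1. Relative Langlands duality

Let $C$ be a smooth projective connected complex curve, and let
$$\mathbb L_n\colon \mathrm{Dmod}(\mathrm{Bun}_n)\xrightarrow{\sim}\mathrm{IndCoh}_{\mathrm{Nilp}}(\mathrm{Loc}_n)$$
be the Geometric Langlands equivalence [GLC] for $\mathrm{GL}_n$, normalized as in §3. Ben-Zvi, Sakellaridis and Venkatesh conjecture that the equivalence takes the period sheaf of a hyperspherical variety to the $L$-sheaf of its dual [BZSV, Conjecture 12.1.1].

Fix $0\le m\le n$ and consider $T^*\mathrm{Hom}(\mathbf C^m,\mathbf C^n)$, with its action of $\mathrm{GL}_m\times\mathrm{GL}_n$. For $m=n$ its dual is $T^*(\mathrm{GL}_n\times\mathbf A^n)$. For $m<n$ its dual is the equivariant Slodowy slice of hook type $(n-m,1^m)$; see [BZSV, Na, Di]. This is a twisted cotangent bundle of $(\mathrm{GL}_m\times\mathrm{GL}_n)/(\mathrm{GL}_m\ltimes U_{m,n})$, where $U_{m,n}\subset \mathrm{GL}_n$ is the unipotent radical of type $(m+1,1^{n-m-1})$.

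**1.1.1. Automorphic period sheaf.** Let $Y_{m,n}$ be the stack of maps $\varphi\colon E\to E'$ between bundles of ranks $m$ and $n$, and let $\pi$ be its projection to $\mathrm{Bun}_m\times\mathrm{Bun}_n$. Set
$$\mathcal P_{m,n}=\pi_!\mathbf C\,\big[(n-1)\deg E'-(2n-m-1)\deg E\big].\tag{1.1}$$

**1.1.2. Spectral period sheaf.** We define a correspondence
$$\mathrm{Loc}_m\xleftarrow{q}Z_{m,n}\xrightarrow{p}\mathrm{Loc}_n$$
and an object $\mathcal E\in\mathrm{IndCoh}(Z_{m,n})$.

If $m=n$, then $Z_{n,n}$ is the derived stack of local systems $\sigma$ with a flat section $\mathbf 1\to\sigma$. Both maps forget the section, and $\mathcal E=\omega$.

If $r=n-m\geq1$, then $Z_{m,n}$ classifies flags of local systems
$$\sigma_m\subset\sigma_{m+1}=\sigma_m\oplus\mathbf 1\subset\sigma_{m+2}\subset\cdots\subset\sigma_n$$
with isomorphisms $\sigma_{m+j}/\sigma_{m+j-1}\cong\ell_j$. Here $\ell_1=\mathbf 1$, and $\ell_2,\dots,\ell_r\in B\mathbf G_m$ are lines, regarded as constant local systems. The maps $q$ and $p$ record $\sigma_m$ and $\sigma_n$. The trace of the extension class of $\ell_{j+1}$ by $\ell_j$ is a point $\kappa_j$ of $\mathrm{Hom}(\ell_{j+1},\ell_j)[-1]$. We put
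$$\mathcal E=\exp(\kappa_1)\otimes^!\cdots\otimes^!\exp(\kappa_{r-1}),$$
where $\exp$ is the spectral exponential sheaf (§4.1).

In both cases, writing $\tau(\sigma)=\sigma^\vee$, the $L$-sheaf is
$$\mathcal L_{m,n}=(\tau q\times p)_*\mathcal E .$$

**1.1.3. The duality conjecture.** The Whittaker and group cases of the conjecture are part of the Geometric Langlands equivalence. Feng–Wang [FW] proved the Tate case. For the Hecke period and a singular Rankin–Selberg period on $\mathrm{GL}_2$, they matched the two sides up to an extension class. Suzuki [Su] treated the constant sheaf, for every reductive group. Chen–Wang [CW] treated the Gross–Prasad period over a component of the irreducible locus.

For matrices, Lysenko [Ly] showed that theta lifting commutes with Hecke operators. V. Lafforgue and Lysenko [LL] proved its compatibility with Whittaker coefficients when $n=m+1$, and on this basis predicted that it is the Langlands functoriality functor.

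### 1.2. Results

We write $A\approx B$ if $A\cong B[c]$ for one integer $c$, the same on all connected components. We write $\Psi$ for the projection to nilpotent singular support.

**Theorem 1.2.1.** *For all $0\le m\le n$, we have*
$$(\mathbb L_m\otimes\mathbb L_n)(\mathcal P_{m,n})\approx\Psi(\mathcal L_{m,n}).$$
*Equivalently, the theta functor $\Theta_{m,n}\colon\mathrm{Dmod}(\mathrm{Bun}_m)\to\mathrm{Dmod}(\mathrm{Bun}_n)$ with kernel $\mathcal P_{m,n}$ corresponds to*
$$F\mapsto\Psi\, p_*(q^!F\otimes^!\mathcal E).$$

For $m=n$, the theorem identifies the Godement–Jacquet kernel, singular matrices included, with the standard $L$-sheaf on the diagonal. For $n=m+1$ it says that theta lifting is direct image along $\sigma\mapsto\sigma\oplus\mathbf 1$, which is the prediction of [LL]. For $n\geq m+2$ it describes Arthur functoriality on the whole derived category. The cases $m=n=1$ and $m=0$ recover the Tate case of [FW] and the constant sheaf case of [Su] for $\mathrm{GL}_n$.

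The theorem yields a second family of dual pairs. For $1\le a\le n-1$, consider flags of vector bundles
$$E_a\subset E_{a+1}=E_a\oplus\Omega^{n-a}\subset E_{a+2}\subset\cdots\subset E_n,\qquad E_j/E_{j-1}=\Omega^{n+1-j}\quad(j>a),$$
where $\Omega$ is the canonical bundle. Pull back the exponential $D$-module $\psi$ by the sum of the extension classes between consecutive line bundles. Let $\mathcal H_{a,n}$ be its $!$-direct image to $\mathrm{Bun}_n$, shifted by $[(2a-n-1)\deg E_n]$.

**Theorem 1.2.2.** *For $1\le a\le n-1$, we have $\mathbb L_n(\mathcal H_{a,n})\approx\Psi\,p_*\mathcal E$, where $p$ and $\mathcal E$ are attached to $Z_{n+1-a,n}$.*

This is the global geometric form of hook-type duality, whose representation-theoretic form is studied in [GW]. The case $a=n-1$ is the period of $\mathrm{GL}_n/\mathrm{GL}_{n-1}$. The case $n=2$ is the Hecke period, so the extension problem of [FW, §7] is resolved up to the overall shift.

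| | $X$ | $G=\check G$ | $\check X$ |
|---|---|---|---|
| Godement–Jacquet | $\mathrm{Mat}_{n\times n}$ | $\mathrm{GL}_n\times \mathrm{GL}_n$ | $\mathrm{GL}_n\times\mathbf A^n$ |
| Theta, $m<n$ | $\mathrm{Mat}_{n\times m}$ | $\mathrm{GL}_m\times\mathrm{GL}_n$ | $\check G/(\mathrm{GL}_m\ltimes U_{m,n},\psi)$ |
| Hook, $a+m=n+1$ | $G/(\mathrm{GL}_a\ltimes U_{a,n},\psi)$ | $\mathrm{GL}_n$ | $\check G/(\mathrm{GL}_m\ltimes U_{m,n},\psi)$, or $\mathbf A^n$ if $a=1$ |

*Figure 1. The dual pairs treated in this paper.*

**Remark 1.2.3.** As in [FW], we use the form of the conjecture with nilpotent singular support. The twist by a square root of the $\varepsilon$-line in [BZSV], and the central part of the shearing, have been moved to the automorphic side. There they account for the translation in §3.1 and the shift in (1.1). We do not compute the remaining constant shift, and we do not claim that our isomorphisms are canonical.

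### 1.3. Methods

Stratifying matrices by rank leads to extension problems like those in [FW], with more and more strata as the rank grows. We use two arguments that compute no extension classes.

**1.3.1. Corank one.** When $n=m+1$, Hecke operators and the Whittaker sheaf determine the image of $\mathcal P_{m,n}$ in $\mathrm{QCoh}$. Here we use versions of the results of [Ly] and [LL], which we reprove in the form needed. A uniform estimate for Hecke translates of $\mathcal P_{m,n}$, coming from Artin vanishing, then shows that this image determines $\mathcal P_{m,n}$. The idea of passing from $\mathrm{QCoh}$ to $\mathrm{IndCoh}$ through a cohomological bound comes from the construction of the Langlands functor in [GLC].

**1.3.2. Eisenstein series of large degree.** We reach all other ranks by composing a known theta functor with an Eisenstein functor built from a line bundle of very large degree. Over a given quasi-compact open set, the composite is exactly the next theta functor. This is related to Rallis's tower property [Ra]. On the spectral side, the composite differs from the predicted functor by Eisenstein series of large weight, and these vanish on the same open set.

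**1.3.3. Spectral Fourier analysis.** The spectral calculation needs root exchange, in the sense of [GRS], on stacks of local systems. We obtain it from an inversion formula for the spectral exponential sheaf (Proposition 4.2.1). This formula is a form of linear Koszul duality. It plays the role that the derived Fourier transform of [FW, FYZ] plays on the automorphic side.

## 2. Notation and conventions

### 2.1. Geometry

We work over $\mathbf C$ and fix a point $x\in C$. Both $\mathrm{Bun}_0$ and $\mathrm{Loc}_0$ are points. For a perfect complex $K$, we write $\mathrm{Tot}\,K$ for the derived vector bundle whose points are sections of $K$. "Amplitude" means cohomological Tor-amplitude.

On the spectral side, $R\Gamma$ and $R\mathrm{Hom}$ denote de Rham cohomology of $C$. They have amplitude $[0,2]$, and $R\Gamma(\sigma)^\vee=R\Gamma(\sigma^\vee)[2]$. All spectral stacks are derived, quasi-compact and almost of finite type, with affine stabilizers. For such stacks $f_*$ and $f^!$ are continuous on $\mathrm{IndCoh}$, and they satisfy base change and the projection formula [DG1].

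### 2.2. Singular support

Let $\Psi$ and $\Psi_0$ be the right adjoints to the inclusions of $\mathrm{IndCoh}_{\mathrm{Nilp}}$ and $\mathrm{QCoh}$ in $\mathrm{IndCoh}$. We have $\omega_{\mathrm{Loc}_n}\approx\mathcal O$. Under Serre duality, $\Psi$ and $\Psi_0$ are dual to the respective inclusions, up to a shift [AG].

For a linear algebraic group $H$, consider $H$-connections with a simple pole at $x$. This stack is smooth along $\mathrm{Loc}_H$, since the obstruction space there is $H^2(C\setminus x,\mathfrak h)=0$. Let $\mathrm{Loc}_H^{\log}$ be a smooth open neighborhood of $\mathrm{Loc}_H$. Then $\mathrm{Loc}_H\subset \mathrm{Loc}_H^{\log}$ is the derived zero locus of the residue, a section of the bundle $\mathfrak h_x$ [AG, §10.6].

This presentation gives natural operators $\mathfrak h_x\otimes F\to F[2]$ on $\mathrm{IndCoh}(\mathrm{Loc}_H)$. For reductive $H$, an object has nilpotent singular support exactly when the invariants of positive degree in $\mathrm{Sym}\,\mathfrak h$ act on it locally nilpotently.

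# Part 1. Tools

## 3. Geometric Langlands equivalence

We use four known compatibilities of the equivalence, stated in §§3.1–3.4.

### 3.1. Whittaker compatibility

Let $\mathcal N_n$ classify bundles with a full flag whose graded pieces, starting from the subbundle, are $\Omega^{n-1},\dots,\Omega,\mathcal O$. The sum of the extension classes is a function on $\mathcal N_n$. Let $W_n$ be the $!$-direct image to $\mathrm{Bun}_n$ of the pullback of $\psi$. We compose the equivalence of [GLC] with a translation by a power of $\Omega^{1/2}$, so that
$$\mathbb L_n(W_n)\approx\mathcal O.$$

### 3.2. Hecke compatibility

As in [FW], upper modifications correspond to the universal local system $\sigma$. Let
$$H^d\colon\mathrm{Dmod}(\mathrm{Bun}_n)\to\mathrm{Dmod}(\mathrm{Bun}_n\times C^d)$$
be pull-push from $E$ to $E_d$ along chains of length-one modifications $E\supset E_1\supset\dots\supset E_d$, shifted by $[d(n-1)]$. It corresponds to tensoring with $(\sigma^\vee)^{\boxtimes d}$. This is compatible with restriction in $C^d$ and with the $S_d$-action given by fusion.

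The translation $T\colon E\mapsto E(x)$ corresponds to tensoring with $\det\sigma_x$. For a representation $V$, we write $V*F$ for the Hecke operator at $x$. It corresponds to tensoring with the vector bundle $V_x$.

We place local systems on $C^d$ so that their stalks lie in degree $0$. The families we restrict are locally acyclic over $C^d$, so their $*$- and $!$-restrictions agree up to the usual shift.

### 3.3. Eisenstein compatibility

Define $\mathrm{Eis}\colon\mathrm{Dmod}(\mathrm{Bun}_1\times\mathrm{Bun}_m)\to\mathrm{Dmod}(\mathrm{Bun}_{m+1})$ by $*$-pullback and $!$-pushforward along the stack of extensions
$$0\to L\otimes\Omega^m\to\widetilde E\to E\to0,$$
shifted by its relative dimension over $\mathrm{Bun}_1\times\mathrm{Bun}_m$. Define $\mathrm{Eis}^{\rm spec}$ by $!$-pullback and $*$-pushforward along the stack of extensions
$$0\to\sigma\to\widetilde\sigma\to\lambda\to0,\qquad(\lambda,\sigma)\in\mathrm{Loc}_1\times\mathrm{Loc}_m .$$
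The functor $\mathrm{Eis}^{\rm spec}$ preserves nilpotent singular support [AG, §13.2]. By Part III of [GLC],
$$\mathbb L_{m+1}\circ\mathrm{Eis}\approx\mathrm{Eis}^{\rm spec}\circ(\mathbb L_1\otimes\mathbb L_m).\tag{3.1}$$

We have written out the $\rho$-translation of [GLC] in our normalization. With $*$-pullback on the spectral side, the automorphic extensions would be $0\to L\to\widetilde E\to E\otimes\Omega\to0$. The two pullbacks differ by a shift of $\det R\mathrm{Hom}(\lambda,\sigma)$, which acts as the translation $(L,E)\mapsto(L\otimes\Omega^m,E\otimes\Omega^{-1})$.

For $e\in\mathbf Z$, put
$$\mathrm{Eis}_e(F)=\mathrm{Eis}(\delta_{\mathcal O(ex)}\boxtimes F),\qquad \mathrm{Eis}^{\rm spec}_e(F)=\mathrm{Eis}^{\rm spec}\big((\lambda_x^e\otimes\omega)\boxtimes F\big).$$
These correspond under (3.1). Up to a constant, the shift in $\mathrm{Eis}_e$ is $[\deg E]$.

Sheaves on $\mathrm{Loc}_1$ are graded by the weight of scalar automorphisms, with $\lambda_x$ of weight one. Weight corresponds to degree on $\mathrm{Bun}_1$. Let $\mathsf E_{\ge e}\subset\mathrm{IndCoh}(\mathrm{Loc}_n)$ be the stable subcategory generated under colimits by the objects $\mathrm{Eis}^{\rm spec}(G)$, where $G\in \mathrm{IndCoh}(\mathrm{Loc}_1\times\mathrm{Loc}_{n-1})$ has weight at least $e$ in the first variable.

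**Lemma 3.3.1.** *Let $U\subset\mathrm{Bun}_n$ be a quasi-compact open substack. For $e\gg0$, we have $\mathbb L_n^{-1}\Psi(F)|_U=0$ for all $F\in\mathsf E_{\ge e}$.*

*Proof.* It suffices to show that $\Psi\,\mathrm{Eis}^{\rm spec}\cong\mathrm{Eis}^{\rm spec}\Psi$. The lemma then follows from (3.1), because the line subbundles of bundles in $U$ have degree bounded above.

Let $P$ be the parabolic, $M$ its Levi quotient and $\mathfrak n$ its nilradical. Let $z_1,\dots,z_n$ be homogeneous generators of the invariants in $\mathrm{Sym}\,\mathfrak{gl}_n$. Their restrictions $\bar z_i$ cut out the nilpotent cone of $\mathfrak m$. So the cone of $\Psi G\to G$ is a finite extension of objects on which some $\bar z_i$ is invertible. We must therefore show that if $\bar z_i$ is invertible on $G$, then $z_i$ is invertible on $\mathrm{Eis}^{\rm spec}(G)$.

Factor $\mathrm{Loc}_P\to\mathrm{Loc}_n$ as
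$$\mathrm{Loc}_P\xrightarrow{\iota}\mathrm{Loc}_P^{\log}\times_{\mathrm{Loc}_n^{\log}}\mathrm{Loc}_n\longrightarrow\mathrm{Loc}_n.$$
The middle stack is the zero locus of the residue in $\mathfrak{gl}_{n,x}$, so the second direct image commutes with the operators of §2.2. On $\iota_*$ of the pullback of $G$, the operators in $\mathfrak p_x$ act through $\mathfrak p_x\to\mathfrak m_x$ and the action on $G$. Invertibility is local, so we may trivialize the $P$-torsor at $x$. Since $z_i-\bar z_i\in\mathfrak n\cdot\mathrm{Sym}\,\mathfrak{gl}_n$, the operator $z_i$ then acts as $\bar z_i$. ∎

### 3.4. Compatibility with duality

The equivalence matches miraculous duality with Serre duality, up to the Chevalley involution and a shift. See Part III of [GLC], [Lin], and [Su, Proposition 2.1]. In terms of kernels,
$$(\mathbb L_n\otimes\mathbb L_n)(\Delta_!\mathbf C)\approx(\tau\otimes\mathrm{Id})\,\Psi(\Delta_*\omega).\tag{3.2}$$

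### 3.5. Recognizing kernels

For $d,j\ge0$, set
$$M_{d,j}=(\sigma^\vee)^{\boxtimes d}\otimes(\det\sigma_x)^j\in\mathrm{QCoh}(\mathrm{Loc}_n)\otimes\mathrm{Dmod}(C^d).$$
Antisymmetrization gives maps $a\colon M_{d,j}\to M_{d+n,j+1}|_{C^d\times x^n}$.

**Lemma 3.5.1.** *Let $\Phi,\Phi'$ be continuous functors out of $\mathrm{QCoh}(\mathrm{Loc}_n)$. Suppose that, in the homotopy category, there are $S_d$-equivariant isomorphisms $\Phi(M_{d,j})\cong\Phi'(M_{d,j})$ which commute with the maps $a$ up to nonzero scalars. Then $\Phi\cong\Phi'$.*

*Proof.* The stack of flat maps $\phi\colon\sigma_1\to\sigma_2$ is affine over $\mathrm{Loc}_n\times\mathrm{Loc}_n$. Its algebra of functions is $\bigoplus_d K_d$, where
$$K_d=R\Gamma\big(C^d,\sigma_1^{\boxtimes d}\otimes(\sigma_2^\vee)^{\boxtimes d}\big)^{S_d}[2d].$$
The diagonal is the open locus $\det\phi_x\ne0$. Therefore
$$\Delta_*\mathcal O=\bigoplus_{e\in\mathbf Z}\operatorname*{colim}_j\,K_{e+nj}\otimes(\det\sigma_{1,x})^{-j}\otimes(\det\sigma_{2,x})^{j}.$$
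Each transition map is a composite of $a$ in the second variable, antisymmetrization in the first, the Gysin map of $C^d\times x^n\subset C^{d+n}$, and symmetrization.

Apply $\mathrm{Id}\otimes\Phi$ and $\mathrm{Id}\otimes\Phi'$. After rescaling, the hypothesis identifies the resulting sequences in the homotopy category, so their colimits are isomorphic. Their direct sums over $e$ are the kernels of $\Phi$ and $\Phi'$. ∎

Now let $\mathrm{Loc}=\mathrm{Loc}_m\times\mathrm{Loc}_n$. Call $\mathcal K\in\mathrm{IndCoh}_{\mathrm{Nilp}}(\mathrm{Loc})$ *Hecke-bounded* if, for every compact object $G$, there is an integer $c$ such that $\mathrm{Hom}(V_x\otimes G,\mathcal K)$ lies in degrees $\ge c$ for all finite-dimensional representations $V$.

**Lemma 3.5.2.** *Two Hecke-bounded objects with isomorphic images under $\Psi_0$ are isomorphic.*

*Proof.* We show that a Hecke-bounded $\mathcal K$ satisfies $\mathrm{Hom}(G,\mathcal K)\cong\mathrm{Hom}(\Psi_0G,\Psi_0\mathcal K)$ for all $G$. We may assume that $G$ is compact, hence coherent.

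Let $\iota\colon\mathrm{Loc}\to\mathrm{Loc}^{\log}$ be the embedding and put $QG=\mathrm{cone}(\iota^*\iota_*G\to G)$. The complex $\iota^*\iota_*G$ is perfect. By the Koszul resolution, $QG$ is a finite extension of the objects $\Lambda^i\mathfrak g_x^\vee\otimes G[i+1]$ with $i\ge1$, where $\mathfrak g=\mathfrak{gl}_m\oplus\mathfrak{gl}_n$. Hence $Q^NG$ is a finite extension of objects $V_x\otimes G[j]$ with $j\ge2N$.

It follows that $\Psi_0$ kills $\operatorname{colim}_NQ^NG$. The fiber of $G\to\operatorname{colim}_N Q^NG$ lies in $\mathrm{QCoh}$, so this fiber is $\Psi_0G$. Finally, $\mathrm{Hom}(Q^NG,\mathcal K)$ lies in degrees $\ge c+2N$, so its limit over $N$ is zero. ∎

**Lemma 3.5.3.** *Let $\mathcal P\neq0$ be a $D$-module on $\mathrm{Bun}_m\times\mathrm{Bun}_n$ which is bounded and holonomic on every quasi-compact open substack. If $\mathcal Q\approx\mathcal P$ on every such substack, then $\mathcal Q\approx\mathcal P$.*

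*Proof.* Choose an exhaustion $U_1\subset U_2\subset\cdots$ by quasi-compact opens with $\mathcal P|_{U_1}\ne0$. A nonzero bounded complex is not isomorphic to a nontrivial shift of itself. So the shift is the same on all $U_i$, and we may take it to be zero.

The algebra $A_i=H^0\mathrm{End}(\mathcal P|_{U_i})$ is finite-dimensional. The set $I_i$ of isomorphisms $\mathcal P|_{U_i}\cong\mathcal Q|_{U_i}$ is an $A_i^\times$-torsor. For fixed $i$, the images of $A_j$ in $A_i$ stabilize. A surjection of finite-dimensional algebras is surjective on units, so the images of $A_j^\times$ stabilize, and hence so do those of $I_j$. Thus $\lim I_i\ne\emptyset$. By the Milnor sequence, an element of this limit comes from a map $\mathcal P\to\mathcal Q$. ∎

## 4. Spectral Fourier analysis

### 4.1. The spectral exponential sheaf

For a vector space $V$, $!$-restriction to the origin identifies $\mathrm{IndCoh}(\mathrm{Tot}\,V[-1])$ with modules over $\mathrm{Sym}(V[-2])$ [AG, §5]. Along linear maps, also in families over a smooth base, $!$-pullback is restriction of scalars and direct image is extension of scalars.

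The spectral exponential sheaf on $\mathbf A^1[-1]/\mathbf G_m$ corresponds to the graded $\mathbf C[u]$-module $\mathbf C[u^{\pm1}]$; see [BZSV, §11.6] and [Su, §2.3]. If $\ell$ is a line bundle on a stack and $f$ is a section of $\ell[-1]$, we write $\exp(f)$ for its $!$-pullback. Then
$$\exp(f)\otimes\ell[-2]\cong\exp(f),\qquad\exp(0)=\bigoplus_{i\in\mathbf Z}\ell^i[-2i]\otimes\omega.\tag{4.1}$$

**Remark 4.1.1.** In [BZSV] and [Su], one takes the exponential of $\sum\kappa_j$ and divides by a single $\mathbf G_m$. Pushing this forward to the quotient by $\mathbf G_m^{r-1}$ turns $\mathbf C[u^{\pm1}]$ into $\mathbf C[u_1^{\pm1},\dots,u_{r-1}^{\pm1}]$. This gives the sheaf $\mathcal E$ of §1.1.2.

### 4.2. Fourier inversion

Fix a base $B$ with a line bundle $\ell$. Write $\int$ for direct image to $B$, and put $K^\dagger=K^\vee\otimes\ell[-1]$ for a perfect complex $K$.

An exact triangle $K\to\widetilde K\xrightarrow{\mathrm{pr}}\mathcal O$ defines an *affine bundle* $A=\mathrm{pr}^{-1}(1)\subset\mathrm{Tot}\,\widetilde K$ modeled on $K$. A map $f\colon\widetilde K\to\ell[-1]$ is an *affine function* on $A$. Its *linear part* $f|_K$ is a section of $K^\dagger$. Let $B_0\to B$ be the derived zero locus of the linear part. On $B_0$, the map $f$ factors through $\mathrm{pr}$ and gives a section $f_0$ of $\ell[-1]$.

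**Proposition 4.2.1.** *Suppose that $K$ is the fiber of a map $K_0\to K'$, where $K_0$ is a vector bundle and $K'$ has amplitude $[0,1]$. Then*
$$\int_A\exp(f)\;\cong\;\int_{B_0}\exp(f_0)\otimes\det(K)^{-1}[\operatorname{rk}K].$$

*Proof.* **Step 1: $K$ has amplitude $[0,1]$ and $\widetilde K=K\oplus\mathcal O$.** Write $f=(e,c)$, with $e$ the linear part. The map $z\colon B_0\to B$ is a closed embedding. The map $\pi\colon A\to B$ is quasi-smooth, with relative dualizing complex $\det(K)^{-1}[\operatorname{rk}K]$.

Let $\pi_0$ be the base change of $\pi$ to $B_0$. Then $z^!\int_A\exp(f)=\pi_{0*}\pi_0^!\exp(f_0)$. The unit of $(\pi_0^*,\pi_{0*})$ and the adjunction $(z_*,z^!)$ give a map
$$z_*\exp(f_0)\otimes\det(K)^{-1}[\operatorname{rk}K]\longrightarrow\int_A\exp(f).\tag{4.2}$$
It commutes with base change. For a direct sum, it is the composite of the maps obtained by integrating over one summand at a time.

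We may check that (4.2) is invertible after $!$-restriction to reduced strata of $B$ and passage to smooth covers. So we may assume that $\ell$ is trivial and $K$ is a sum of copies of $\mathcal O$ and $\mathcal O[-1]$. This leaves two cases, in which we take $(e,c)$ to be universal.

Suppose $K=\mathcal O$, with coordinate $s$. Then $\mathrm{IndCoh}(B)$ is the category of $\mathbf C[v,u]$-modules. The source of (4.2) is $\mathbf C[v,u^{\pm1}][1]$. The target is $\mathbf C[s,u^{\pm1}][1]$, with $v$ acting by $su$. The map sends $1$ to $1$, so it is invertible.

Suppose $K=\mathcal O[-1]$. Then $\mathrm{IndCoh}(B)$ is the category of $\mathbf C[e,u]$-modules. The target is obtained from $\mathbf C[e,u^{\pm1}][1]$, with $v$ acting by $eu$, by setting $v=0$. So both sides are isomorphic to $\mathbf C[u^{\pm1}][1]$, supported at $e=0$. The degree-zero endomorphisms of this module are scalars. The map (4.2) is nonzero, because its adjoint is split injective. So it is invertible.

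**Step 2: $K$ has amplitude $[0,1]$.** On $\mathrm{Tot}\,\widetilde K\times_B\mathrm{Tot}\,\ell[-1]$, with coordinates $(\xi,t)$, consider
$$\exp\big(f(\xi)+t(1-\mathrm{pr}\,\xi)\big).$$
We integrate it in two ways using Step 1. Integrating over $t$ imposes $\mathrm{pr}\,\xi=1$, and gives $\int_A\exp(f)\otimes\ell[-1]$. Integrating over $\xi$ imposes $f=t\cdot\mathrm{pr}$. This locus is $B_0$, with $t=f_0$, so we get $\int_{B_0}\exp(f_0)\otimes\det(K)^{-1}[\operatorname{rk}K+1]$. Now apply (4.1).

**Step 3: the general case.** Let $A_0$ be the affine bundle obtained from $A$ by pushout along $K\to K_0$. Then $A$ is the zero locus of the induced map $A_0\to\mathrm{Tot}\,K'$. Let $A'$ be the space of extensions $\tilde f$ of $f$ to an affine function on $A_0$. It is an affine bundle modeled on $K'^\dagger$, which has amplitude $[0,1]$.

Integrate $\exp(\tilde f(s))$ over $A_0\times_BA'$ using Step 2. As a function of $\tilde f$, its linear part is the image of $s$ in $K'$. So integration over $\tilde f$ gives $\int_A\exp(f)$, twisted by $\det(K'^\dagger)^{-1}[-\operatorname{rk}K']$. Integration over $s$ imposes that $\tilde f$ is constant. This locus is $B_0$, so we get $\int_{B_0}\exp(f_0)$, twisted by $\det(K_0)^{-1}[\operatorname{rk}K_0]$.

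The ratio of the twists is $\det(K)^{-1}[\operatorname{rk}K]\otimes(\ell^{-1}[2])^{\operatorname{rk}K'}$. We conclude by (4.1). ∎

The proposition applies to $K=R\Gamma(\sigma)$ for any family of local systems, with $K_0=\sigma_x$.

### 4.3. Excision

Let $K$ have amplitude in $[0,\infty)$. Let $z$ be the zero section of $\mathrm{Tot}\,K$ and $j$ its open complement. For $F\in\mathrm{IndCoh}(\mathrm{Tot}\,K)$, the fiber of $F\to j_*j^!F$ has an exhaustive increasing filtration with graded pieces
$$z_*(\mathrm{Sym}^iK\otimes z^!F),\qquad i\ge0.\tag{4.3}$$
For $F=\omega$ this is the filtration by infinitesimal neighborhoods [GR, Chapter 9, §5]. The general case follows by tensoring with $F$. By base change, the same statement holds for the zero locus of any section of $K$.

## 5. Theta functors

### 5.1. Existence

The functors $f^*$ and $f_!$ are only partially defined on $D$-modules, so the existence of theta functors needs proof. Let $a,b$ be the projections from $Y_{m,n}$ to $\mathrm{Bun}_m$ and $\mathrm{Bun}_n$.

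**Proposition 5.1.1.** *For arbitrary ranks $m,n$, there is a continuous functor $\theta\colon\mathrm{Dmod}(\mathrm{Bun}_m)\to\mathrm{Dmod}(\mathrm{Bun}_n)$ such that*
$$(\mathrm{Id}\otimes\theta)(F)=(\mathrm{id}\times b)_!(\mathrm{id}\times a)^*F$$
*for every algebraic stack $X$ locally of finite type and every holonomic $F$ on $X\times\mathrm{Bun}_m$.*

*Proof.* Let $s\colon S\to\mathrm{Bun}_n$ be a smooth map from an affine scheme. After base change to $S$, the map $a_S$ is schematic and of finite type. So $R_S=a_{S*}b_S^!$ is continuous, and $\mathrm{Id}\otimes R_S$ is given by the same correspondence with parameters.

It suffices to show that $R_S$ preserves limits. It then has a left adjoint $\theta_S$, and $\mathrm{Id}\otimes\theta_S$ is left adjoint to $\mathrm{Id}\otimes R_S$. By base change the $\theta_S$ are compatible with smooth pullback, so they define $\theta$.

Limits can be tested on co-truncative quasi-compact opens of $\mathrm{Bun}_m$ [DG2]. Factor $\varphi$ as $E\twoheadrightarrow I\subset J\subset E'$, where $J$ is the saturation of the image $I$. Over such an open, the rank of $I$ and the degrees of $I$ and $J$ give a finite stratification. So $R_S$ is a finite extension of the functors given by the strata. Each of these is a composite of four functors:

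1. Pull-push from $S$ along the space of subbundles $J\subset E'$. Its left adjoint is $s^*\mathrm{Eis}_!(-\boxtimes\mathbf C)$, which exists by [DG3].
2. Pull-push along the space of modifications $I\subset J$. Both projections are smooth and proper.
3. External product with the dualizing sheaf in the variable $\ker\varphi$. Its left adjoint is compactly supported cohomology of the stack of bundles, which exists by [Ga, Corollary 4.3.2].
4. The functor $\mathrm{Eis}_*$ for $E\twoheadrightarrow I$. Its left adjoint $\mathrm{CT}_!$ exists by [DG3].

All four have left adjoints, so they preserve limits. ∎

Let $\Theta_{m,n}$ be $\theta$ with the shift (1.1). By dualizing bundles, we also obtain a functor $\Theta_{m,n}^t$ in the opposite direction, with the same kernel. Thus
$$\mathcal P_{m,n}=(\mathrm{Id}\otimes\Theta_{m,n})(\Delta_!\mathbf C)=(\Theta^t_{m,n}\otimes\mathrm{Id})(\Delta_!\mathbf C).$$
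Put $S_{m,n}(F)=p_*(q^!F\otimes^!\mathcal E)$ and $S^t_{m,n}(F)=q_*(p^!F\otimes^!\mathcal E)$. By (3.2) and §2.2, Theorem 1.2.1 for $(m,n)$ is equivalent to each of
$$\mathbb L_n\Theta_{m,n}\mathbb L_m^{-1}\approx\Psi S_{m,n},\qquad\mathbb L_m\Theta^t_{m,n}\mathbb L_n^{-1}\approx\Psi\,\tau S^t_{m,n}\tau.\tag{5.1}$$

### 5.2. Unfolding

Let $m\ge2$ and $n\ge m-1$. Let $X_0$ classify maps $\varphi\colon E\to Q$ with $E\in\mathrm{Bun}_n$ and $Q\in\mathcal N_m$. For $1\le i\le m-1$, let $X_i$ classify:

- a flag of subbundles $E_1\subset\dots\subset E_i\subset E$ with $E_j/E_{j-1}=\Omega^{m-1-j}$;
- a point $Q\in\mathcal N_{m-i}$;
- a map $\varphi\colon E/E_{i-1}\to Q$ which is the identity on the line subbundles $\Omega^{m-1-i}$.

Pull back $\psi$ to $X_i$ by the sum of all extension classes between consecutive line bundles in the flags. Let $F_i$ be its $!$-direct image to $\mathrm{Bun}_n$.

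**Lemma 5.2.1.** *We have $F_0\approx F_{m-1}[2(m-1)\deg E]$.*

*Proof.* Both $X_i$ and $X_{i+1}$ map to the stack classifying $E$, its flag up to $E_i$, a point $\bar Q\in\mathcal N_{m-i-1}$, and a map $\bar\varphi\colon E/E_i\to\bar Q$. Over this stack, $\bar\varphi$ induces
$$f\colon V'=R\mathrm{Hom}(\Omega^{m-2-i},E/E_i)\longrightarrow V=R\mathrm{Hom}(\Omega^{m-2-i},\bar Q).$$
Let $\iota\in V$ be the first step of the flag of $\bar Q$. Let $e'\in V'^\vee$ be the class of the extension $E/E_{i-1}$, with $e'=0$ if $i=0$. Then
$$X_i=\{e\in V^\vee: f^\vee e=e'\},\qquad X_{i+1}=\{s\in V':fs=\iota\}.$$
Apart from a common term, the functions on these stacks are $\langle e,\iota\rangle$ and $\langle e',s\rangle$.

The derived Fourier transform satisfies $\mathrm{FT}_{V'}f^*\cong f^\vee_!\,\mathrm{FT}_V[\operatorname{rk}V-\operatorname{rk}V']$ [FW, §3; FYZ]. Apply this to $\iota_!\mathbf C$ and restrict to $e'$. Since $\mathrm{FT}_V$ includes the shift $[\operatorname{rk}V]$, we obtain
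$$F_i\cong F_{i+1}[2(\operatorname{rk}V'-\operatorname{rk}V)]\approx F_{i+1}[2\deg E].\qquad ∎$$

When $n=m-1$, we have $X_{m-1}=\mathcal N_{m-1}$. After renaming the rank, this gives the Whittaker compatibility of [LL] in the form
$$\Theta^t_{m,m+1}(W_{m+1})\approx W_m.\tag{5.2}$$
For $m=0$, this identity is immediate.

# Part 2. Examples

## 6. Theta period in corank one

### 6.1. Setup

Let $n=m+1$, and let $i\colon\mathrm{Loc}_m\to\mathrm{Loc}_n$ be the map $\sigma\mapsto\sigma\oplus\mathbf 1$. Up to a constant, the shift in (1.1) is the Euler characteristic $\chi=\chi(E^\vee\otimes E')$. In this section we use the shift $[\chi]$, and abbreviate $\mathcal P=\mathcal P_{m,n}$ and $\Theta^t=\Theta^t_{m,n}$.

**Theorem 6.1.1.** *Theorem 1.2.1 holds for $n=m+1$. That is, $\Theta_{m,n}$ corresponds to $\Psi i_*$ and $\Theta^t$ corresponds to $\Psi i^!$, up to shift.*

### 6.2. Spectral side

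The sheaf $\mathcal L_{m,n}$ is the direct image of $\omega_{\mathrm{Loc}_m}$ along a schematic map, so it is bounded below. For coherent $G$, the objects $V_x\otimes G$ are bounded above uniformly in $V$. Hence $\Psi\mathcal L_{m,n}$ is Hecke-bounded.

Since $\omega\approx\mathcal O$ on both stacks, the restriction of $i^!$ to $\mathrm{QCoh}(\mathrm{Loc}_n)$ is a shift of $i^*$.

### 6.3. Automorphic side

**6.3.1. A local model.** Let $\mathfrak B$ classify $a+b$ points of $C$, with sum $D$, together with bundles $E,E'$ of ranks $m,n$ on the divisor $D$. Let $\mathfrak J\to\mathfrak B$ be the vector bundle of maps $\varphi\colon E\to E'$ on $D$.

Let $\nu\colon\widetilde{\mathfrak J}\to\mathfrak J$ classify factorizations of $\varphi$ of the form
$$E\subset E_1\subset\dots\subset E_b\longrightarrow E'_a\subset\dots\subset E'_1\subset E',$$
with length-one modifications at the given points. These data depend only on the restrictions to $D$. Set $\mathcal S_{a,b}=\nu_*\mathbf C[-2b]$.

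A lower modification of $E'$ decreases $\chi$ by $m$, and contributes the Hecke shift $n-1=m$. An upper modification of $E$ decreases $\chi$ by $n$, and contributes $m-1=n-2$. So the kernel of $H^b\Theta^tH^a$ is obtained by pulling $\mathcal S_{a,b}[\chi]$ back to $Y_{m,n}\times C^{a+b}$ and applying $\pi_!$.

The next lemma is a version of Lysenko's Hecke relation [Ly] with several moving points.

**Lemma 6.3.2.**

1. *On each fiber $J$ of $\mathfrak J\to\mathfrak B$, the complex $\mathcal S_{a,b}[\dim J]$ is perverse.*
2. *There are $S_d$-equivariant isomorphisms*
$$\alpha_d\colon\mathcal S_{d,0}\cong\bigoplus_{I\subset\{1,\dots,d\}}\mathcal S_{0,I},$$
*where $\mathcal S_{0,I}$ is pulled back from the points indexed by $I$. Away from the diagonals, $\alpha_d$ is the product of $d$ copies of $\alpha_1$.*

*Proof.* First take a single point, so that $J=\mathrm{Hom}(\mathbf C^m,\mathbf C^{m+1})$. The stratum $\dim\ker\varphi=c$ has codimension $c(c+1)$.

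For $(a,b)=(1,0)$, the map $\nu$ is birational, with fiber $\mathbf P^c$ over this stratum. It is semismall, and the relevant strata are $c=0$ and $c=1$. For $(a,b)=(0,1)$, the fiber is $\mathbf P^{c-1}$, and $\nu$ is a small resolution of the locus $c\ge1$. The decomposition theorem gives $\alpha_1\colon\mathcal S_{1,0}\cong\mathbf C\oplus\mathcal S_{0,1}$.

In general, $\nu$ is proper and $\widetilde{\mathfrak J}$ is a vector bundle over a tower of projective bundles on $\mathfrak B$. So $\mathcal S_{a,b}$ is universally locally acyclic over $\mathfrak B$. Away from the diagonals it is a product of the one-point sheaves, hence perverse up to the stated shift. By local acyclicity, it is perverse on every fiber and is the intermediate extension from the complement of the diagonals. The product of the copies of $\alpha_1$ therefore extends uniquely, and the extension is $S_d$-equivariant. ∎

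**Proposition 6.3.3.** *The restriction of $\mathbb L_m\Theta^t\mathbb L_n^{-1}$ to $\mathrm{QCoh}(\mathrm{Loc}_n)$ is a shift of $i^*$.*

*Proof.* Twisting both bundles by $\mathcal O(x)$ shows that $\Theta^tT\cong T\Theta^t$. Together with $\alpha_d$ and (5.2), this gives $S_d$-equivariant isomorphisms
$$\Theta^tH^dT^jW_n\approx\bigoplus_IH^IT^jW_m,$$
with a shift independent of $d$ and $j$. Here $H^I$ is constant in the variables outside $I$. The object $H^dT^jW_n$ corresponds to $M_{d,j}$, and the right side corresponds to $i^*M_{d,j}$. By Lemma 3.5.1, it remains to check compatibility with antisymmetrization.

Restrict $\alpha_{d+n}$ to $C^d\times x^n$ and take the sign part for $S_n$. On the left, $\Lambda^n\sigma_x^\vee$ acts by $E'\mapsto E'(-x)$. So we obtain $\mathcal S_{d,0}[-mn]$, formed for the pair $(E,E'(-x))$. On the right, the rank $m$ local system satisfies $\Lambda^n(\sigma_x^\vee\oplus\mathbf 1)=\Lambda^m\sigma_x^\vee$. So we obtain $\bigoplus_I\mathcal S_{0,I}[-mn]$, formed for the pair $(E(x),E')$.

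Twisting by $\mathcal O(x)$ identifies these two pairs. We must compare the resulting isomorphism with $\alpha_d$. By local acyclicity, it is enough to do so where the $d$ points are distinct and different from $x$. There $\alpha_{d+n}$ is the product of $\alpha_d$ and $\alpha_n|_{x^n}$. The sign part of the second factor is an automorphism of a shifted constant sheaf on the linear subspace $\varphi_x=0$. It is therefore a nonzero scalar. ∎

**Proposition 6.3.4.** *For every finite-dimensional representation $V$ of $\mathrm{GL}_m\times\mathrm{GL}_n$, the stalks of $V*\mathcal P$ lie in degrees $\ge0$. Consequently $(\mathbb L_m\otimes\mathbb L_n)(\mathcal P)$ is Hecke-bounded.*

*Proof.* We may assume that $V$ is irreducible. Up to determinant twists, it is a summand of a product of tensor powers of the standard representations, or of their duals. So $V*\mathcal P$ is a summand of a translate of the kernel of $H^b\Theta^tH^a$, with all points equal to $x$. The stalk of this kernel at $(E,E')$ is
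$$R\Gamma_c\big(\mathrm{Hom}(E,E'),\mathrm{ev}^*\mathcal S_{a,b}\big)[\chi],$$
where $\mathrm{ev}\colon\mathrm{Hom}(E,E')\to J$ is restriction to $D$.

Let $I$ and $N$ be the image and kernel of $\mathrm{ev}$. Restriction to a linear subspace lowers perverse degrees by at most its codimension. By Lemma 6.3.2(1), $\mathcal S_{a,b}|_I$ therefore lies in perverse degrees $\ge\dim I$. By Artin vanishing, its compactly supported cohomology lies in degrees $\ge\dim I$. So the stalk lies in degrees at least
$$\dim I+2\dim N-\chi\;\ge\;\dim\mathrm{Hom}(E,E')-\chi\;\ge\;0.$$

A compact $D$-module $G$ is the $!$-extension of a bounded complex on a quasi-compact open substack [DG2]. Hence $\mathrm{Hom}(V*G,\mathcal P)=\mathrm{Hom}(G,V^\vee*\mathcal P)$ is bounded below uniformly in $V$. ∎

### 6.4. Comparison

By (3.2), the objects $(\mathbb L_m\otimes\mathbb L_n)(\mathcal P)$ and $\Psi\mathcal L_{m,n}$ are, up to $\tau$ and a shift, the kernels of $\mathbb L_m\Theta^t\mathbb L_n^{-1}$ and $\Psi i^!$. By §2.2, their images under $\Psi_0$ depend only on the restrictions of these functors to $\mathrm{QCoh}(\mathrm{Loc}_n)$. These restrictions agree up to shift, by Proposition 6.3.3 and §6.2. Both objects are Hecke-bounded, so Lemma 3.5.2 proves Theorem 6.1.1. ∎

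## 7. Godement–Jacquet period

### 7.1. Setup

Let $\varpi\colon Z'\to\mathrm{Loc}_n$ be the stack of flat maps $\sigma\to\mathbf 1$. Then $\tau S^t_{n,n}\tau=\varpi_*\varpi^!$. Let $i\colon\mathrm{Loc}_n\to\mathrm{Loc}_{n+1}$ be as in §6.

**Theorem 7.1.1.** *Theorem 1.2.1 holds for $m=n$.*

The case $n=0$ is trivial, so we assume $n\ge1$.

### 7.2. Spectral side

**Proposition 7.2.1.** *There is a natural transformation $i^!\,\mathrm{Eis}_e^{\rm spec}\to\varpi_*\varpi^!$ whose fiber takes values in $\mathsf E_{\ge e}$.*

*Proof.* By base change, $i^!\mathrm{Eis}^{\rm spec}_e(F)$ is computed on the stack of surjections $\sigma'\oplus\mathbf 1\twoheadrightarrow\lambda$. We pull $F$ back along the kernel $\sigma$, tensor with $\lambda_x^e$, and push forward along $\sigma'$. The restriction of the surjection to $\mathbf 1$ is a section $v$ of $R\Gamma(\lambda)$.

*Open stratum.* Where $v\ne0$, it trivializes $\lambda$. The surjection is then determined by a flat map $\sigma'\to\mathbf 1$, and $\sigma\cong\sigma'$. So this stratum contributes $\varpi_*\varpi^!F$.

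*Closed stratum.* The derived zero locus of $v$ classifies extensions $0\to\sigma''\to\sigma'\to\lambda\to0$, and there $\sigma=\sigma''\oplus\mathbf 1$. By (4.3), the fiber of restriction to the open stratum is filtered with graded pieces
$$\mathrm{Eis}^{\rm spec}\Big(\big(\lambda_x^e\otimes\mathrm{Sym}^jR\Gamma(\lambda)\otimes\omega\big)\boxtimes i'^!F\Big),\qquad j\ge0,$$
where $i'(\sigma'')=\sigma''\oplus\mathbf 1$. These have weight $e+j$. ∎

### 7.3. Automorphic side

**Proposition 7.3.1.** *Let $U\subset\mathrm{Bun}_n$ be a quasi-compact open substack. For $e\gg0$, the kernel of $\Theta^t_{n,n+1}\mathrm{Eis}_e$ agrees with $\mathcal P_{n,n}$ on $U\times\mathrm{Bun}_n$, up to shift.*

*Proof.* Put $L=\Omega^n(ex)$. The kernel is the $!$-direct image of a shifted constant sheaf on the stack of extensions $0\to L\to\widetilde E\to E'\to0$ equipped with a map $E\to\widetilde E$.

For $e\gg0$, we have $\mathrm{Ext}^1(E,L)=0$ for all $E\in U$. This stack is then a vector bundle stack over $Y_{n,n}$, of rank $\deg E'-\deg E$. Up to a constant, the total shift is
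$$\big(n\deg E'-(n+1)\deg E\big)+\deg E'-2(\deg E'-\deg E)=(n-1)(\deg E'-\deg E).$$
The three terms come from $\Theta^t_{n,n+1}$, from $\mathrm{Eis}_e$, and from integration along the fibers. The sum is the shift in (1.1). ∎

### 7.4. Comparison

Let $\mathcal Q=(\mathbb L_n\otimes\mathbb L_n)^{-1}\Psi\mathcal L_{n,n}$. By Theorem 6.1.1 and (3.1), the functor $\Theta^t_{n,n+1}\mathrm{Eis}_e$ corresponds to a shift of $\Psi i^!\mathrm{Eis}_e^{\rm spec}$.

Fix $U$ and take $e\gg0$. By Proposition 7.2.1 and Lemma 3.3.1, the kernel of this functor is a shift of $\mathcal Q$ on $U\times\mathrm{Bun}_n$. By Proposition 7.3.1, it is also a shift of $\mathcal P_{n,n}$ there. Lemma 3.5.3 now proves Theorem 7.1.1. ∎

## 8. Theta period in higher corank

### 8.1. Setup

Let $n=m+1+r$ with $r\ge1$. The following statement completes the proof of Theorem 1.2.1, by induction on $n-m$ starting from Theorem 6.1.1.

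**Theorem 8.1.1.** *If Theorem 1.2.1 holds for $(m+1,n)$, then it holds for $(m,n)$.*

### 8.2. Spectral side

**Proposition 8.2.1.** *There is a constant $c$ with the following property. For every $e$, there is a natural transformation from $S_{m+1,n}\mathrm{Eis}^{\rm spec}_e$ to a shift of $S_{m,n}$ whose fiber takes values in $\mathsf E_{\ge e-c}$.*

The proof occupies the rest of this subsection. Consider the following data:

- local systems $\sigma\subset\sigma'$ of ranks $m$ and $n$;
- a filtration of $\sigma'/\sigma$, with graded pieces as listed below;
- a flat section $\mathbf 1\to\sigma'$ lifting the inclusion of $\ell_1=\mathbf 1$ in $\sigma'/\sigma$.

For $1\le j\le r$, let $\mathcal A_j$ and $\mathcal B_j$ be the stacks of such data whose graded pieces, starting from the subobject, are
$$\mathcal A_j:\quad \ell_1,\dots,\ell_{j-1},\ \ell_j\oplus\lambda,\ \ell_{j+1},\dots,\ell_r,$$
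$$\mathcal B_j:\quad \ell_1,\dots,\ell_j,\ \lambda,\ \ell_{j+1},\dots,\ell_r.$$
Here $\lambda\in\mathrm{Loc}_1$ and $\ell_2,\dots,\ell_r\in B\mathbf G_m$. The direct sum decomposition is part of the data.

On $\mathcal A_j$, let $\kappa_i$ be the trace of the component in $R\mathrm{Hom}(\ell_{i+1},\ell_i)[1]$ of the extension class between adjacent graded pieces. For a line bundle $N$ on $\mathrm{Loc}_1$, let $I_j(F,N)$ be the direct image along $\sigma'\colon\mathcal A_j\to\mathrm{Loc}_n$ of
$$N\otimes\Big(\sigma^!F\otimes^!\exp(\kappa_1)\otimes^!\cdots\otimes^!\exp(\kappa_{r-1})\Big).$$
Since $\ell_1$ is trivial, (4.1) shows that tensoring this object with any $\ell_i$ only shifts it.

By base change,
$$S_{m+1,n}\mathrm{Eis}^{\rm spec}_e(F)=I_1(F,\lambda_x^e).$$
Indeed, the rank $m+1$ local system in the composite correspondence is the preimage of $\lambda$ in $\sigma'$.

**8.2.2. Root exchange.** For $j<r$, we claim that
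$$I_j(F,N)\approx I_{j+1}\big(F,N\otimes\det R\Gamma(\lambda^\vee)^{-1}\big).\tag{8.1}$$

Both $\mathcal A_j$ and $\mathcal A_{j+1}$ map to $\mathcal B_j$. On each, all factors of the integrand except $\exp(\kappa_j)$ are pulled back from $\mathcal B_j$. So it suffices to compare the two direct images of $\exp(\kappa_j)$ to $\mathcal B_j$.

On $\mathcal B_j$, let $\rho$ be the rank two subquotient $0\to\ell_j\to\rho\to\lambda\to0$. Let $\eta\in R\mathrm{Hom}(\ell_{j+1},\rho)[1]$ be the next extension class. Then $\mathcal A_j\to\mathcal B_j$ is the affine bundle of retractions $\xi\colon\rho\to\ell_j$, modeled on $K=R\mathrm{Hom}(\lambda,\ell_j)$. The function $\kappa_j$ is the affine function $\xi\mapsto\mathrm{tr}(\xi\circ\eta)$.

Take $\ell=\mathrm{Hom}(\ell_{j+1},\ell_j)$. Poincaré duality gives $K^\dagger=R\mathrm{Hom}(\ell_{j+1},\lambda)[1]$, and the linear part of $\kappa_j$ is the image of $\eta$. Its zero locus classifies splittings of the extension of $\ell_{j+1}$ by $\lambda$, so it is $\mathcal A_{j+1}$. A splitting lifts $\eta$ to $R\mathrm{Hom}(\ell_{j+1},\ell_j)[1]$. The constant value of the affine function is the trace of this lift, which is $\kappa_j$ on $\mathcal A_{j+1}$. Proposition 4.2.1 now gives (8.1).

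It follows that $S_{m+1,n}\mathrm{Eis}^{\rm spec}_e(F)\approx I_r(F,N)$, where the weight of $N$ differs from $e$ by a constant.

**8.2.3. Unfolding.** On $\mathcal B_r$, let $\eta\in R\mathrm{Hom}(\lambda,\ell_r)[1]$ be the class of the top extension. Its zero locus is $\mathcal A_r$. Adjoin one more line $\ell_{r+1}$, and work over $\mathcal B_r\times B\mathbf G_m$ with
$$K=R\mathrm{Hom}(\ell_{r+1},\lambda),\qquad\ell=\mathrm{Hom}(\ell_{r+1},\ell_r).$$
Then $K^\dagger=R\mathrm{Hom}(\lambda,\ell_r)[1]$.

Apply Proposition 4.2.1 to the linear function $s\mapsto\mathrm{tr}(\eta\circ s)$ on $\mathrm{Tot}\,K$. It identifies the direct image of $\exp(\mathrm{tr}(\eta\circ s))$ with a twist of the direct image of $\exp(0)$ from $\mathcal A_r\times B\mathbf G_m$. By (4.1), pushing forward along $B\mathbf G_m$ selects exactly one summand of the twisted $\exp(0)$. That summand is a shifted power of $\ell_r$.

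So, up to shift, $I_r(F,N)$ is the direct image from $\mathrm{Tot}\,K$ to $\mathrm{Loc}_n$ of
$$N'\otimes\Big(\sigma^!F\otimes^!\exp(\kappa_1)\otimes^!\cdots\otimes^!\exp(\kappa_{r-1})\otimes^!\exp(\mathrm{tr}(\eta\circ s))\Big),\tag{8.2}$$
where $N'=N\otimes\det R\Gamma(\lambda)$. The weight of $N'$ is $e-c$, for a constant $c$ independent of $e$. We decompose (8.2) according to the vanishing of $s$.

**8.2.4. Open stratum.** Where $s\ne0$, it identifies $\lambda$ with $\ell_{r+1}$. This open substack is $Z_{m,n}$, and $\mathrm{tr}(\eta\circ s)=\kappa_r$ on it. The line bundle $N'$ becomes a power of $\ell_{r+1}$, so it acts by a shift. This stratum therefore contributes a shift of $S_{m,n}(F)$.

**8.2.5. Closed stratum.** By (4.3), the fiber of restriction to the open stratum is filtered by direct images from $\mathcal B_r\times B\mathbf G_m$. On the zero section, the last factor of (8.2) is $\exp(0)$. Pushing forward along $B\mathbf G_m$ again selects one summand.

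A point of $\mathcal B_r$ is a point of $Z_{m,n-1}$ together with an extension of $\lambda$ by its rank $n-1$ local system. By base change, the graded pieces are shifts of
$$\mathrm{Eis}^{\rm spec}\Big(\big(N'\otimes\mathrm{Sym}^iR\Gamma(\lambda)\otimes\omega\big)\boxtimes S_{m,n-1}(F)\Big),\qquad i\ge0.$$
These lie in $\mathsf E_{\ge e-c}$. All the identifications above are natural in $F$, so Proposition 8.2.1 follows. ∎

### 8.3. Automorphic side

**Proposition 8.3.1.** *Let $U\subset\mathrm{Bun}_n$ be a quasi-compact open substack. For $e\gg0$, the kernel of $\Theta_{m+1,n}\mathrm{Eis}_e$ agrees with $\mathcal P_{m,n}$ on $\mathrm{Bun}_m\times U$, up to shift.*

*Proof.* Put $L=\Omega^m(ex)$. The kernel comes from the stack of extensions $0\to L\to\widetilde E\to E\to0$ equipped with a map $\widetilde E\to E'$.

For $e\gg0$, we have $\mathrm{Hom}(L,E')=0$ for all $E'\in U$, so the map factors through $E$. The stack is then the vector bundle stack $\mathrm{Tot}\,R\mathrm{Hom}(E,L)[1]$ over $Y_{m,n}$. Its rank is $\deg E$ plus a constant. Up to a constant, the total shift is
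$$(n-1)\deg E'-(2n-m-2)\deg E+\deg E-2\deg E,$$
which is the shift in (1.1). ∎

### 8.4. Comparison

By hypothesis and (3.1), the functor $\Theta_{m+1,n}\mathrm{Eis}_e$ corresponds to a shift of $\Psi S_{m+1,n}\mathrm{Eis}^{\rm spec}_e$. Fix $U$ and take $e\gg0$. Propositions 8.2.1 and 8.3.1, together with Lemma 3.3.1, show that
$$\mathcal P_{m,n}\approx(\mathbb L_m\otimes\mathbb L_n)^{-1}\Psi\mathcal L_{m,n}\quad\text{on }\mathrm{Bun}_m\times U.$$
Lemma 3.5.3 gives the global isomorphism. This proves Theorem 8.1.1, and hence Theorem 1.2.1. ∎

## 9. Hook periods

### 9.1. Setup

Let $1\le a\le n-1$ and $m=n+1-a$, so that $2\le m\le n$. We evaluate Theorem 1.2.1 on the Whittaker sheaf $W_m$.

### 9.2. Spectral side

Since $\mathbb L_m(W_m)\approx\omega$, we have $S_{m,n}\mathbb L_m(W_m)\approx p_*\mathcal E$.

### 9.3. Automorphic side

Apply $E\mapsto E^\vee\otimes\Omega^{m-1}$ to all bundles in Lemma 5.2.1. This preserves $\mathcal N_m$. It may change the signs of the extension classes, but these can be restored by rescaling the graded pieces.

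The stack $X_0$ becomes the stack of maps $Q\to E$ with $Q\in\mathcal N_m$. The stack $X_{m-1}$ becomes the stack of flags defining $\mathcal H_{a,n}$. The degree of $E$ changes sign, up to a constant. Including the shift in (1.1), the total degree-dependent shift is
$$\big((n-1)-2(m-1)\big)\deg E=(2a-n-1)\deg E.$$
Hence $\Theta_{m,n}(W_m)\approx\mathcal H_{a,n}$.

### 9.4. Comparison

By (5.1) and the two calculations above,
$$\mathbb L_n(\mathcal H_{a,n})\approx\mathbb L_n\Theta_{m,n}(W_m)\approx\Psi S_{m,n}\mathbb L_m(W_m)\approx\Psi\,p_*\mathcal E.$$
This proves Theorem 1.2.2. ∎
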